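\documentclass[a4paper,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage{amsmath, amsthm, amssymb}
\title[Brennan's problem in space]{Brennan's problem and the sharp Hardy exponent for quasiconformal mappings in space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{fjthm}{Fusco-Julin Theorem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Hs}{\mathbb{H}}
\newcommand{\Sn}{\partial\B}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Ow}{\mathcal{O}}
\newcommand{\Ha}{\mathcal{H}^{n-1}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\eps}{\varepsilon}
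\newcommand{\sd}{\mathbin{\triangle}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dv}{div}

\begin{document}

\begin{abstract}
Let $f$ be a $K$-quasiconformal mapping of the unit ball of $\R^n$ onto an arbitrary domain, and let $\beta=(2K)^{1/(n-1)}$. We prove the analogue of Brennan's conjecture in every dimension for all sufficiently large $K$: the averaged derivative of $f^{-1}$ is $p$-integrable for $n\beta/(\beta+1)<p<n\beta/(\beta-1)$, and this range is sharp. We also show that the exponent $(n-1)/\beta$ for membership in the classical and the intrinsic Hardy spaces is best possible if and only if $K\geq 2^{n-2}$.
\end{abstract}

\maketitle

\section{Introduction}
Let $\B$ be the unit ball of $\R^n$, $n\geq2$. A homeomorphism $f:\B\to\Omega\subset\R^n$ is \textit{$K$-quasiconformal} if $f\in W^{1,n}_{loc}$ and $|Df|^n\leq KJ_f$ almost everywhere. We measure the distortion of $f$ near the boundary by
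\[
a_f(x)=\frac{d(f(x),\partial\Omega)}{1-|x|}.
\]
For a conformal mapping of the disk this is comparable to $|f'(x)|$, and in general it is comparable to the averaged derivative of Astala and Gehring \cite{AG}. For the inverse $g=f^{-1}$ we put $a_g=1/(a_f\circ g)$. We write $f\in H^p$ if
\[
\sup_{0<r<1}\int_{\Sn}|f(r\omega)|^p\,d\sigma<\infty,
\]
and $f\in H^p_I$ if the same holds with $|f(x)|$ replaced by the path distance $|f(x)|_I$ from $f(0)$ to $f(x)$ in $\Omega$. Koskela and Benedict \cite{KB} introduced the intrinsic spaces and proved that $H^p_I$ and $H^p$ contain the same conformal mappings of the disk, by controlling $|f|_I$ with $d(f,\partial\Omega)$.

How large can $|f|_I$ be, and how small can $d(f,\partial\Omega)$ be? For conformal mappings the Koebe function is extremal in both questions. By Prawitz's theorem $f\in H^p$ for $p<1/2$. Brennan's conjecture \cite{Br}, that $g'\in L^p(\Omega)$ for $4/3<p<4$, was recently proved in \cite{OAI}, and a shorter proof is given in \cite{BIPS}.

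Much less is known in space. Astala and Koskela \cite{AK1} proved that $|Dg|\in L^p(\Omega)$ for some $p>n$. Jerison and Weitsman \cite{JW} proved that $f\in H^p$ for some $p>0$, and the work of Nolder \cite{No} and of Astala and Koskela \cite{AK2} gives the range $p<(n-1)/\beta$, which is sharp for $n=2$. Here and throughout the paper
\[
\beta=(2K)^{1/(n-1)}.
\]
As far as we know, for $n\geq3$ the best exponent has not been found in either problem for any $K>1$. Our main result solves the second problem for all large $K$, with no assumption on $\Omega$.

\begin{theorem}\label{mainthm}
For each $n\geq2$ there is $K_0(n)$ with the following property. If $K\geq K_0(n)$ and $f$ is a $K$-quasiconformal mapping of $\B$, then
\[
|\{x\in\B: a_f(x)<t\,a_f(0)\}|\leq C(n,K)\,t^{n/(\beta-1)}\qquad\text{for all }t>0.
\]
The exponent $n/(\beta-1)$ is best possible.
\end{theorem}

To pass from $a_g$ to $|Dg|$ one also needs interior regularity. Let $q(n,K)$ be the supremum of those $q$ for which $\int_{f(\frac12\B)}|Dg|^q$ is uniformly bounded over all $K$-quasiconformal $f$ with $a_f(0)=1$. Gehring \cite{Ge} proved that $q(n,K)>n$.

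\begin{corollary}\label{maincor}
Let $K\geq K_0(n)$, let $f:\B\to\Omega$ be $K$-quasiconformal and let $g=f^{-1}$. Then
\begin{equation}\label{range}
\int_\Omega a_g^p<\infty\qquad\text{whenever}\qquad \frac{n\beta}{\beta+1}<p<\frac{n\beta}{\beta-1}.
\end{equation}
If in addition $p<q(n,K)$, then $\int_\Omega|Dg|^p<\infty$. There is an $f$ for which both integrals diverge for every $p$ outside the range in \eqref{range}.
\end{corollary}

With $n=2$ and $K=1$ the range in \eqref{range} would read $4/3<p<4$. In the plane the corollary also follows from \cite{OAI,BIPS} and Astala's area distortion theorem \cite{As}, by factoring $f$ through a conformal map. No such factorization is available in space, and our proof uses none of these results. We do not study the interior exponent; see \cite{SHI,SHI2} for recent work on it. The value suggested by the radial stretch is $n\gamma/(\gamma-1)$ with $\gamma=K^{1/(n-1)}<\beta$, and this value would make the extra condition in the corollary redundant.

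For the Hardy spaces we find exactly when the planar formula carries over.

\begin{theorem}\label{hardythm}
Let $n\geq2$ and $K\geq1$. Every $K$-quasiconformal mapping $f$ of $\B$ satisfies
\[
\sigma\Big(\Big\{\omega\in\Sn:\sup_{0<r<1}|f(r\omega)|_I>t\,a_f(0)\Big\}\Big)\leq C(n,K)\,t^{-(n-1)/\beta},\qquad t>0,
\]
and so $f\in H^p_I\subset H^p$ for $p<(n-1)/\beta$. If $K\geq2^{n-2}$, then some such $f$ is not in $H^{(n-1)/\beta}$. If $K<2^{n-2}$, then there is $p>(n-1)/\beta$ such that every such $f$ is in $H^p_I$.
\end{theorem}

Thus in three-space the best exponent is $\sqrt{2/K}$ precisely when $K\geq2$. One mapping, a spatial Koebe function, is extremal for both theorems; see Section 6. Our constant $K_0(n)$ is not explicit, and we do not know whether Theorem \ref{mainthm} holds for all $K\geq2^{n-2}$.

Here is the idea behind Theorem \ref{mainthm}. When a ball centered on $\partial\Omega$ is expanded, the isoperimetric inequality gives a sharp lower bound for the growth of its preimage. We expand many balls at once, and we lose something whenever two of them collide. For large $K$ each loss is small, but the number of collisions is unbounded. The losses are recovered as follows. Preimages that grow at nearly the minimal rate are close to half-balls resting on the boundary, and the region just above such a half-ball cannot be filled at the minimal rate by the growth of the others.

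The expansion of balls is modelled on the constructions of Jerrard \cite{Je} and Sandier \cite{Sa} for Ginzburg-Landau vortices, and the half-balls come from the stability theorem of Fusco and Julin \cite{FJ}. The closest earlier result in spirit is that of Carleson and Makarov \cite{CM}, that the Koebe function gives the order of growth of the means of large negative powers of $|f'|$.

\section{Basic Definitions}
We write $|E|$ for Lebesgue measure, $\sigma$ for surface measure on $\Sn$, and $\kappa=\sigma(\Sn)/2$. Balls are open. The radius of a ball $Q$ is $r(Q)$, and $tQ$ is the concentric ball of radius $t\,r(Q)$. The Whitney ball at $x\in\B$ is $B_x=B(x,(1-|x|)/2)$. In the half-space $\Hs=\{x_n>0\}$ we use the half-balls
\[
H(c,\rho)=B(c,\rho)\cap\Hs,\qquad c\in\partial\Hs,
\]
which have volume $\kappa\rho^n/n$.

Quasiconformal mappings of $\Hs$ are defined as those of $\B$, and composition with sense-preserving M\"obius maps does not change $K$. We use the following standard facts, see \cite{Va,Re,Ge}. Quasiconformal mappings preserve null sets in both directions and obey the change of variables formula. A locally bounded sequence of $K$-quasiconformal mappings is bounded in $W^{1,q}_{loc}$ for some $q>n$. A subsequence converges locally uniformly to a $K$-quasiconformal mapping or to a constant, and its derivatives and Jacobians converge weakly.

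Let $U\subset\Hs$ have finite perimeter and volume $\kappa\rho^n/n$. We denote its reduced boundary in $\Hs$ by $\Sigma(U)$ and its outer normal by $\nn$. By reflection and the isoperimetric inequality, the \textit{deficit}
\[
\Delta(U)=\Ha(\Sigma(U))-\kappa\rho^{n-1}
\]
is nonnegative. If $u\in W^{1,1}_{loc}(\Hs)$, $U_s=\{u<s\}$ and $\phi\geq0$ is a Borel function, then
\[
\int_\Hs\phi\,|\nabla u|\,dx=\int_\R\int_{\Sigma(U_s)}\phi\,d\Ha\,ds .
\]
Moreover, for almost every $s$ we have $\nn=\nabla u/|\nabla u|$ almost everywhere on $\Sigma(U_s)$. See \cite{AFP}.

The constants $C$ and $c$ may change from line to line. They depend only on $n$ unless we say otherwise.

\section{Koebe, Level set estimates, and Fusco-Julin}
The first lemma is the usual quasiconformal form of Koebe's theorem, see \cite{AG} and \cite[Section 2]{AK2}.

\begin{lemma}\label{koebe}
If $f:\B\to\Omega$ is $K$-quasiconformal, $x\in\B$ and $z\in B_x$, then the quantities
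\[
d(f(x),\partial\Omega),\quad d(f(z),\partial\Omega),\quad d(f(x),\partial f(B_x)),\quad \diam f(B_x),\quad |f(B_x)|^{1/n}
\]
are comparable, with constants depending only on $n$ and $K$.
\end{lemma}

We also need estimates that are uniform in $K$. Let $F$ be a $K$-quasiconformal mapping of $\B$ or $\Hs$ onto $\Omega$, let $y\notin\Omega$, and set
\begin{equation}\label{udef}
u=\frac1\beta\log|F-y|.
\end{equation}
Since $K\beta^{-n}=1/(2\beta)$, a change of variables gives
\begin{equation}\label{energy}
\int_{F^{-1}(E)}|\nabla u|^n\,dx\leq\frac1{2\beta}\int_E\frac{dz}{|z-y|^n}
\qquad\text{and}\qquad
\int\phi(u)|\nabla u|^n\,dx\leq\kappa\int_\R\phi(s)\,ds
\end{equation}
for Borel sets $E$ and Borel functions $\phi\geq0$.

\begin{lemma}\label{osclemma}
Suppose that $F$ is defined on $B(x,R)$.
\begin{itemize}
\item[(a)] If $0<r<R$, then $\osc_{B(x,r)}u\leq C(\log(R/r))^{-1/(n-1)}$.
\item[(b)] If $u(x)<s$ and $0<t\leq1$, then $|\{u<s+t\}|\geq c\,t^{(n-1)^2}R^n$.
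\end{itemize}
\end{lemma}
\begin{proof}
Since $F$ is open and omits $y$, the function $u$ obeys the maximum and minimum principles. If $v$ is a truncation of $u$, then Morrey's inequality gives
\begin{equation}\label{morrey}
|v(z)-v(z')|^n\leq C|z-z'|\int_{\partial B(x,\varrho)}|\nabla v|^n\,d\Ha,\qquad z,z'\in\partial B(x,\varrho),
\end{equation}
for almost every $\varrho<R$.

For (a), truncate $u$ at its infimum and supremum over $B(x,r)$, and let $o$ be their difference. Then $v$ has oscillation $o$ on each sphere with $r<\varrho<R$. By \eqref{morrey} and \eqref{energy}, $o^n\log(R/r)\leq Co$.

For (b), truncate $u$ at $s$ and $s+t$. By \eqref{energy}, the integral in \eqref{morrey} is at most $4\kappa t/R$ for a set of $\varrho\in(R/2,R)$ of length at least $R/4$. Each of these spheres contains a point where $v=s$. Hence it contains a cap of radius $c\,t^{n-1}R$ on which $v<s+t$. Now integrate in $\varrho$.
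\end{proof}

For the rest of this section $F$ is defined on $\Hs$ and $y\in\partial\Omega$. As long as $V(s)=|\{u<s\}|$ is finite, define $\rho(s)$, $\Delta(s)$ and $w$ by
\[
V(s)=\kappa\rho(s)^n/n,\qquad \Delta(s)=\Delta(\{u<s\}),\qquad w=\rho(u)|\nabla u|.
\]
Let $\psi(t)=t^n-nt+n-1$. This function is nonnegative on $[0,\infty)$ and vanishes only at $1$. The next lemma is the classical isoperimetric proof of H\"older continuity (see \cite{Re}), with the error terms retained.

\begin{lemma}\label{mono}
Let $a<b$, $V(b)<\infty$ and $A=\{a<u<b\}$. Then
\begin{equation}\label{mono1}
V(b)\geq e^{n(b-a)}V(a),\qquad \int_Aw^n\leq n(b-a)V(b),
\end{equation}
and for every measurable $Z\subset A$
\begin{equation}\label{mono2}
\int_{A\setminus Z}\psi(w)+n\int_a^b\rho\Delta\,ds\leq(n-1)\Big(|A\setminus Z|-(e^{n(b-a)}-1)V(a)\Big)+n\int_Zw.
\end{equation}
\end{lemma}
\begin{proof}
Put $I=\kappa\int_a^b\rho^n\,ds=n\int_a^bV\,ds$. By \eqref{energy} and the coarea formula,
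\[
\int_Aw^n\leq I,\qquad\int_Aw=I+\int_a^b\rho\Delta\,ds.
\]
Therefore
\[
\int_A\psi(w)+n\int_a^b\rho\Delta\,ds\leq(n-1)(|A|-I).
\]
In particular $V(b)-V(a)\geq n\int_a^bV\,ds$, and the same holds on all subintervals. Thus $e^{-ns}V(s)$ is nondecreasing. This proves \eqref{mono1} and shows that $I\geq(e^{n(b-a)}-1)V(a)$. To get \eqref{mono2}, use $\psi(w)\geq n-1-nw$ on $Z$.
\end{proof}

To exploit the deficit in \eqref{mono2} we use \cite[Theorem 1.1]{FJ}.

\begin{fjthm}
Let $E\subset\R^n$ have finite perimeter $P(E)$ and let $|E|=|\B|$. Then there is $z\in\R^n$ such that
\[
|E\sd B(z,1)|^2+\int_{\partial^*E}\Big|\nn(x)-\frac{x-z}{|x-z|}\Big|^2d\Ha(x)\leq C\,(P(E)-P(\B)).
\]
\end{fjthm}

\begin{lemma}\label{stab}
Let $0<\eps<1$, and let $U\subset\Hs$ have finite perimeter and volume $\kappa\rho^n/n$. There is $c_U\in\partial\Hs$ such that $|U\sd H(c_U,\rho)|^2\leq C\rho^{n+1}\Delta(U)$ and
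\[
\Ha\big(\{x\in\Sigma(U):|\nn(x)-(x-c_U)/\rho|>\eps\}\big)\leq C_\eps\Delta(U),
\]
where $C_\eps$ depends only on $n$ and $\eps$.
\end{lemma}
\begin{proof}
Let $\rho=1$ and $\Delta=\Delta(U)$. Apply the theorem to the union $E$ of $U$ and its reflection, and let $c_U$ be the projection of $z$ to $\partial\Hs$. The ball $B(z,1)$ and its reflection both differ from $E$ by measure at most $C\sqrt\Delta$. Hence $|z-c_U|\leq C\sqrt\Delta$ when $\Delta$ is below a dimensional constant. This gives the first claim, which is trivial for larger $\Delta$. The second claim is trivial if $\Delta$ is bounded below in terms of $n$ and $\eps$, because $\Ha(\Sigma(U))=\kappa+\Delta$. So we may assume $|z-c_U|<\eps/4$.

Translate $z$ to the origin and put $e(x)=x/|x|$. Then $\int_{\partial^*E}(1-\nn\cdot e)\leq C\Delta$, so the part of $\partial^*E$ where $|\nn-e|>\eps/4$ has measure at most $C_\eps\Delta$. It remains to bound the part where $||x|-1|>\eps/4$. Since $|E|=|\B|$ and $P(\B)\leq P(E)$, the divergence theorem gives
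\[
(n-1)\int_{E\sd\B}\Big|\frac1{|x|}-1\Big|\,dx=\int_\B\dv e-\int_E\dv e=P(\B)-\int_{\partial^*E}\nn\cdot e\leq C\Delta.
\]
Take a radial Lipschitz function $0\leq\chi\leq1$ which is $0$ where $||x|-1|<\eps/8$ and $1$ where $||x|-1|>\eps/4$. Then $|\dv(\chi e)|\leq C_\eps\big||x|^{-1}-1\big|$ and $\int_\B\dv(\chi e)=0$. Consequently
\[
\int_{\partial^*E}\chi\leq C\Delta+\int_E\dv(\chi e)\leq C\Delta+\int_{E\sd\B}|\dv(\chi e)|\leq C_\eps\Delta.\qedhere
\]
\end{proof}

\section{$1/a_f$ is in weak $L^{n/(\beta-1)}$ when $K$ is large}
Most of this section is devoted to the following statement. Theorem \ref{mainthm} is deduced from it at the end.

\begin{proposition}\label{mainprop}
There is $K_0(n)$ such that the following holds for $K\geq K_0(n)$. Let $F:\Hs\to\Omega$ be $K$-quasiconformal, $B^0=B(y_0,2\delta)$ and $M=|F^{-1}(B^0)|<\infty$. Let $\lambda>0$, and let $S$ be a finite union of balls $Q\subset B^0$ that are centered on $\partial\Omega\cap B(y_0,\delta)$ and satisfy $|F^{-1}(Q)|\geq\lambda\,r(Q)^n$. Then
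\[
|F^{-1}(S)|\leq CM\Big(\frac{M}{\lambda\delta^n}\Big)^{1/(\beta-1)}.
\]
\end{proposition}

Put $\nu(E)=|F^{-1}(E\cap B^0)|$ and
\[
h=\beta^{-1/n},\qquad\Lambda=e^{\beta h},\qquad\theta_k=e^{-nkh},\qquad\lambda_k=\lambda\,\theta_k^{\beta-1}.
\]
Taking $K$ large means taking $h$ small. In particular we assume $\beta\geq2$ and $\Lambda\geq16$. Let $k_*$ be the largest integer with $\lambda_{k_*}\geq M(4/\delta)^n$. Then
\[
M_*:=\theta_{k_*}M\leq CM\big(M/(\lambda\delta^n)\big)^{1/(\beta-1)},
\]
so it suffices to prove $\nu(S)\leq CM_*$. This is trivial if $k_*\leq0$, and we assume $k_*\geq1$. Sums over $k$ will run over $0\leq k<k_*$.

All balls in the construction are concentric with balls from the definition of $S$. Call $Q$ \textit{$k$-maximal} if it is the largest ball with its center for which $\nu(Q)\geq\lambda_kr(Q)^n$. Then
\begin{equation}\label{maximal}
\nu(Q)=\lambda_kr(Q)^n,\qquad\nu(tQ)\leq t^n\nu(Q)\quad\text{for }t\geq1.
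\end{equation}
If $k\leq k_*$ then $r(Q)\leq\delta/4$, and if $k<k_*$ then $\Lambda r(Q)\leq e^h\delta/4\leq\delta$. So all the balls used below lie in $B^0$. For $k<k_*$, \eqref{mono1} gives $\nu(\Lambda Q)\geq e^{nh}\nu(Q)=\lambda_{k+1}r(\Lambda Q)^n$. Hence the $(k+1)$-maximal ball $\widehat Q$ concentric with $Q$ exists and contains $\Lambda Q$.

We define finite families $\F_k$ of disjoint $k$-maximal balls, $0\leq k\leq k_*$, and call $k$ the \textit{generation} of their members. By Vitali's lemma we can choose $\F_0$ so that the balls $3Q$, $Q\in\F_0$, cover $S$. Suppose $\F_k$ is given and $k<k_*$. Call $Q\in\F_k$ \textit{steady} if $\nu(\widehat Q)\leq\frac32\nu(Q)$. Give $Q$ the score $\frac65\nu(\widehat Q)$ if it is steady, and $\nu(\widehat Q)$ otherwise. Go through $\F_k$ in order of decreasing score, and \textit{select} $Q$ unless $\widehat Q$ meets $\widehat P$ for some previously selected $P$. Let $\F_{k+1}$ consist of the balls $\widehat Q$ with $Q$ selected.

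The \textit{parent} $Q^+\in\F_{k+1}$ of $Q$ is $\widehat Q$ if $Q$ is selected. Otherwise it is one of the balls $\widehat P$ that prevented the selection. Comparing scores and using \eqref{maximal}, we get
\begin{equation}\label{parent}
\nu(\widehat Q)\leq\tfrac65\nu(Q^+),\qquad 4Q\subset\Lambda Q\subset\widehat Q\subset4Q^+.
\end{equation}
In particular the balls $\widehat Q$ increase along a line of ancestors. A ball is \textit{active} if it is steady and selected, and \textit{idle} otherwise. We write $\F_k=\A_k\cup\I_k$ accordingly, and put $\I_{-1}=\emptyset$.

The region covered at time $k$ is $G_k$, where
\[
G_0=\bigcup_{Q\in\F_0}Q,\qquad G_{k+1}=\bigcup_{Q\in\F_{k+1}}Q\ \cup\bigcup_{P\in\F_k}4P.
\]
By \eqref{parent}, $G_k\subset\bigcup_{Q\in\F_k}4Q\subset G_{k+1}$. Each $z\in G_k$ is given an \textit{owner} $Q_k(z)\in\F_k$ as follows. If $z\in G_{k-1}$, then $Q_k(z)=Q_{k-1}(z)^+$. A point first covered at time $k$ is owned by the ball of $\F_k$ that contains it, if there is one. Otherwise it is owned by $P^+$, where $P$ is the first ball of $\F_{k-1}$ with $z\in4P$. For $Q\in\F_k$ put
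\[
\Ow(Q)=\{z\in G_k:Q_k(z)=Q\}\subset4Q.
\]
We have $\Ow(Q)\subset\Ow(Q^+)$, and the sets $\Ow(P)$, $\Ow(Q)$ of two different balls are disjoint unless one ball is an ancestor of the other. Finally let
\begin{gather*}
Z_k=G_k\setminus\bigcup_{Q\in\A_k}(Q\cap\Ow(Q)),\qquad R_k=G_{k+1}\setminus\Big(G_k\cup\bigcup_{Q\in\A_k}\Lambda Q\Big),\\
m_k=\nu(G_k),\qquad X_k=\sum_{Q\in\I_k}\nu(Q),\qquad X=\sum_k\theta_kX_k.
\end{gather*}
By \eqref{maximal}, $\nu(S)\leq3^nm_0$. Our aim is therefore to prove $m_0\leq CM_*$.

\begin{lemma}\label{basic}
\textup{(a)} If $Q^+$ is idle and $Q^{++}$ has generation less than $k_*$, then $\nu(\widehat{Q^{++}})\geq\frac65\nu(\widehat Q)$.

\textup{(b)} $\nu(Z_k)+\lambda_k|Z_k|\leq C(X_k+X_{k-1})$.
\end{lemma}
\begin{proof}
(a) Write $Q'=Q^+$. If $Q'$ is not steady, then $\nu(\widehat{Q'})\geq\frac32\nu(Q')\geq\frac54\nu(\widehat Q)$ by \eqref{parent}. If $Q'$ is steady, then it is not selected. So $Q^{++}=\widehat P$, where $P$ is disjoint from $Q'$ and has at least the same score. If $P$ is not steady, this says that $\nu(\widehat P)\geq\frac65\nu(\widehat{Q'})$. If $P$ is steady, then
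\[
\nu(\widehat{Q^{++}})\geq\nu(P)+\nu(Q')\geq\tfrac23\big(\nu(\widehat P)+\nu(\widehat{Q'})\big)\geq\tfrac43\nu(\widehat{Q'}).
\]
In each case the claim follows from the inclusions in \eqref{parent}.

(b) By \eqref{maximal} it is enough to show that $Z_k$ is covered by the balls $4P$ with $P\in\I_k\cup\I_{k-1}$. Let $z\in G_k$ lie in none of them. Then $Q_k(z)$ is active. If $z\in G_{k-1}$, then $P=Q_{k-1}(z)$ is also active, and $z\in4P\subset\widehat P=Q_k(z)$. If $z$ is first covered at time $k$, then it lies in a ball of $\F_k$, because $4P\subset\widehat P\in\F_k$ for $P\in\A_{k-1}$. This ball is its owner. In both cases $z\notin Z_k$.
\end{proof}

For $Q\in\A_k$ let $u_Q$, $w_Q$, $\rho$ and $\Delta$ be the functions of Section 3, with $y$ the center of $Q$. Up to a null set,
\[
A(Q)=F^{-1}(\Lambda Q\setminus Q)
\]
is the set where $u_Q$ lies in a certain interval $J_Q$ of length $h$. Split it into the old part $A_0(Q)=A(Q)\cap F^{-1}(G_k)$ and the new part $A_1(Q)=A(Q)\setminus A_0(Q)$. The other balls of $\A_k$ do not meet $\widehat Q$, so
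\begin{equation}\label{old}
G_k\cap(\widehat Q\setminus Q)\subset Z_k,\qquad Q\setminus\Ow(Q)\subset Z_k.
\end{equation}
Define the \textit{excess} of $Q$ and the total excess by
\[
\E(Q)=\int_{A_1(Q)}\psi(w_Q)+n\int_{J_Q}\rho\Delta\,ds,\qquad
\E=\sum_k\theta_k\Big(\nu(R_k)+\sum_{Q\in\A_k}\E(Q)\Big).
\]

\begin{lemma}\label{balance}
We have
\begin{equation}\label{oldw}
\sum_{Q\in\A_k}\int_{A_0(Q)}w_Q\leq Ch(X_k+X_{k-1})
\end{equation}
and
\begin{equation}\label{bal}
m_0+\E\leq CM_*+ChX.
\end{equation}
\end{lemma}
\begin{proof}
An active ball is steady, so $\rho^n\leq C\lambda_kr(Q)^n$ on $J_Q$. By \eqref{energy} and \eqref{old},
\[
\int_{A_0(Q)}w_Q^n\leq C\beta^{-1}\lambda_k|Z_k\cap\Lambda Q|=Ch^n\lambda_k|Z_k\cap\Lambda Q|.
\]
Since $w_Q\leq h+h^{1-n}w_Q^n$, Lemma \ref{basic}(b) gives \eqref{oldw}.

Next apply \eqref{mono2} with $Z=A_0(Q)$ and sum over $\A_k$. We have
\[
\sum_{Q\in\A_k}|A_1(Q)|=m_{k+1}-m_k-\nu(R_k),\qquad\sum_{Q\in\A_k}\nu(Q)\geq m_k-\nu(Z_k).
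\]
Together with \eqref{oldw} and Lemma \ref{basic}(b) this yields
\[
\nu(R_k)+\sum_{Q\in\A_k}\E(Q)\leq(n-1)(m_{k+1}-e^{nh}m_k)+Ch(X_k+X_{k-1}).
\]
Multiply by $\theta_{k+1}$ and sum over $k$. The first term on the right telescopes to at most $(n-1)(M_*-m_0)$, and \eqref{bal} follows.
\end{proof}

It remains to absorb the loss $hX$. We first show that it is essentially enough to count each point once. For $z\in G_{k_*}$ let $\tau(z)$ be the first $k<k_*$ for which $Q_k(z)$ is idle, and put
\[
Y=\int\theta_{\tau(z)}\,d\nu(z),
\]
where the integral extends over the points for which $\tau(z)$ exists.

\begin{lemma}\label{repeat}
If $h$ is small, then $X\leq C\log(1/h)\,Y$.
\end{lemma}
\begin{proof}
Put $X'_k=\sum_{Q\in\I_k}\nu(\Ow(Q))$. A point $z$ of a ball $Q\in\F_k$ is owned by $Q$ unless $z\in G_{k-1}$ and $Q_{k-1}(z)$ is idle. Indeed, if $Q_{k-1}(z)$ is active, then its parent contains $z$ and so equals $Q$. Hence $X_k\leq X'_k+X'_{k-1}$ and $X\leq2\sum_k\theta_kX'_k$.

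Let $N\geq4$ be an integer and $Q\in\I_k$. Call $z\in\Ow(Q)$ \textit{late} if at least $N$ of its earlier owners are idle. We claim that, for a suitable $N\leq C\log(1/h)$, the late points of $\Ow(Q)$ have $\nu$-measure at most $\nu(Q)/4$. A point is counted in $X'_k$ at most $N$ times before it becomes late, so the claim gives $X\leq X/2+2NY$ and proves the lemma.

Let $z=F(x)$ be late, let $l$ be the time when it is first covered, and write $Q_j=Q_j(z)$. Since $z\in4Q_l$ and $\Lambda/4\geq e^{\beta h/2}$, Lemma \ref{osclemma}(b) with $t=h/2$ and $R=x_n$ gives
\[
x_n^n\leq Ch^{-(n-1)^2}\nu(\widehat{Q_l}).
\]
There are at least $(N-3)/2$ indices $j$ of the same parity with $l<j<k-2$ and $Q_j$ idle. By Lemma \ref{basic}(a) and \eqref{parent}, $\nu(\widehat{Q_l})\leq C(5/6)^{N/2}\nu(Q_{k-1})$. Thus, with $P=Q_{k-1}$,
\[
x_n\leq t_P:=(\eta\,\nu(P))^{1/n},\qquad\text{where }\eta=Ch^{-(n-1)^2}(5/6)^{N/2}.
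\]

Let $b=8\cdot4^n$ and $x^\uparrow=(x_1,\dots,x_{n-1},bx_n)$. The set of all $x$ with $F(x^\uparrow)\in4Q$ has measure $\nu(4Q)/b\leq\nu(Q)/8$. Consider the remaining late points with a given previous owner $P$. They satisfy $F(x)\in4P$ and, by \eqref{parent}, $F(x^\uparrow)\notin\Lambda P$. Truncate the function \eqref{udef} associated with the center of $P$ at the levels corresponding to $4P$ and $\Lambda P$. The truncation has $n$-energy at most $\kappa h$, and it changes by at least $h/2$ along the vertical segment $[x,x^\uparrow]$, whose length is at most $bt_P$. By H\"older's inequality on vertical lines, these points $x$ project onto a subset of $\partial\Hs$ of measure at most $Ch^{1-n}t_P^{n-1}$. So they have volume at most $Ch^{1-n}\eta\,\nu(P)$.

The balls $P$ with parent $Q$ are disjoint and lie in $4Q$. Hence the remaining late points have total measure at most $Ch^{1-n}\eta\,\nu(Q)$. This is at most $\nu(Q)/8$ when $N$ is a large enough multiple of $\log(1/h)$.
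\end{proof}

To estimate $Y$ we need the shape of the balls with small excess. Let $\eps>0$ be a small number, to be fixed in Lemma \ref{top} in terms of $n$, and let $h$ be small in terms of $\eps$. Call $Q\in\A_k$ \textit{round} if
\[
\E(Q)\leq\eps^2h\,\nu(Q)\qquad\text{and}\qquad\nu\big(\widehat Q\cap(Z_k\cup R_k)\big)\leq\eps\,\nu(Q).
\]

\begin{lemma}\label{round}
To each round $Q$ one can assign a half-ball $H_Q=H(c_Q,\rho_Q)$ of volume $\nu(Q)$ and a set $\Gamma(Q)\subset A_1(Q)$ such that:
\begin{itemize}
\item[(a)] $\nu(\widehat Q)\leq(1+2\eps)\nu(Q)$, and the preimages of $Q$, $\widehat Q$ and $\Ow(Q)$ each differ from $H_Q$ by a set of measure at most $C\eps\,\nu(Q)$;
\item[(b)] for $x\in\Gamma(Q)$,
\[
\Big|\frac{|x-c_Q|}{\rho_Q}-1\Big|\leq C\eps\qquad\text{and}\qquad\Big|\rho_Q\nabla u_Q(x)-\frac{x-c_Q}{\rho_Q}\Big|\leq C\eps.
\]
\end{itemize}
Moreover, if we put $\Gamma(Q)=\emptyset$ when $Q$ is not round, then every $Q\in\A_k$ satisfies
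\begin{equation}\label{badset}
\int_{A_1(Q)\setminus\Gamma(Q)}(1+w_Q)\leq C_\eps\Big(\E(Q)+h\,\nu\big(\widehat Q\cap(Z_k\cup R_k)\big)\Big).
\end{equation}
\end{lemma}
\begin{proof}
Since $1+t\leq C(t^n+\psi(t))$, \eqref{mono1} shows that every active $Q$ satisfies
\begin{equation}\label{crude}
\int_{A_1(Q)}(1+w_Q)\leq Ch\,\nu(Q)+C\E(Q).
\end{equation}
This proves \eqref{badset} if $Q$ is not round.

Let $Q$ be round. By \eqref{old}, $\widehat Q\setminus Q\subset F(A_1(Q))\cup Z_k\cup R_k$. So \eqref{crude} gives $\nu(\widehat Q\setminus Q)\leq(Ch+\eps)\nu(Q)\leq2\eps\,\nu(Q)$. Using \eqref{old} again, we get $\nu(Q\sd\Ow(Q))\leq3\eps\,\nu(Q)$. For $s\in J_Q$ the set $U_s=\{u_Q<s\}$ lies between the preimages of $Q$ and $\widehat Q$. The bound on $\E(Q)$ provides a level $s$ with $\Delta(s)\leq C\eps^2\rho(s)^{n-1}$. Let $c_Q$ be the center given by Lemma \ref{stab} for this $U_s$. Then (a) holds.

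Let $\Gamma(Q)$ be the set of points of $A_1(Q)$ where (b) holds, with a sufficiently large constant $C$. Where $|w_Q-1|>\eps$ we have $1+w_Q\leq C_\eps\psi(w_Q)$. So it remains to bound the integral of $w_Q$ over the set
\[
E=\{x\in A_1(Q)\setminus\Gamma(Q):|w_Q(x)-1|\leq\eps\}.
\]
By the coarea formula it suffices to prove $\Ha(E\cap\Sigma(U_s))\leq C_\eps\Delta(s)$ for almost every $s\in J_Q$. If $\Delta(s)>\eps^2\rho(s)^{n-1}$, this bound holds for all of $\Sigma(U_s)$. Otherwise the half-ball $H(c_{U_s},\rho(s))$ of Lemma \ref{stab} differs from $H_Q$ by measure at most $C\eps\rho_Q^n$, and hence
\[
|c_{U_s}-c_Q|+|\rho(s)-\rho_Q|\leq C\eps\rho_Q.
\]
On $\Sigma(U_s)$ we have $\rho(s)\nabla u_Q=w_Q\nn$. Therefore the inequalities $|w_Q-1|\leq\eps$ and $|\nn-(x-c_{U_s})/\rho(s)|\leq\eps$ together imply (b). So $E\cap\Sigma(U_s)$ lies in the exceptional set of Lemma \ref{stab}.
\end{proof}

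We collect everything outside the sets $\Gamma(Q)$ in the measure $\mu$ on $\Hs$ with density
\[
\chi_{F^{-1}(G_0)}+\sum_k\theta_k\Big(\chi_{F^{-1}(R_k)}+\sum_{Q\in\A_k}\big(\chi_{A_1(Q)\setminus\Gamma(Q)}+w_Q\,\chi_{A(Q)\setminus\Gamma(Q)}\big)\Big).
\]
By \eqref{badset}, \eqref{oldw} and Lemma \ref{basic}(b),
\begin{equation}\label{mubound}
\mu(\Hs)\leq m_0+C_\eps(\E+hX).
\end{equation}
The sets $\Gamma(Q)$ are pairwise disjoint, since a point is newly covered only once.

Call a round ball \textit{terminal} if it has an idle ancestor with no round ball in between. By Lemmas \ref{basic}(a) and \ref{round}(a), for small $\eps$,
\begin{equation}\label{jump}
\rho_P^n\geq\tfrac{11}{10}\rho_Q^n\quad\text{if $Q$ is terminal and $P\neq Q$ is a round ancestor of $Q$.}
\end{equation}
Fix $a=a(n)\in(0,1/20)$ with $(1+17a)^n<11/10$. For a terminal $Q$ let
\[
W_Q=B(c_Q+\rho_Qe_n,\,4a\rho_Q),
\]
a small ball around the top of $H_Q$. The next lemma is the heart of the proof.

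\begin{lemma}\label{top}
There are $\eps$, $c$ and $C_0$, depending only on $n$, such that for small $h$ the balls $W_Q$ with $Q$ terminal are pairwise disjoint, and
\[
\mu(W_Q)\geq c\,\theta_k\,\nu(Q)
\]
for every terminal $Q$ of generation $k\leq k_*-C_0/h$.
\end{lemma}
\begin{proof}
Suppose that $P\neq Q$ are terminal, $\rho_Q\leq\rho_P$ and $W_P\cap W_Q\neq\emptyset$. Then $\rho_P\leq(1+10a)\rho_Q$ and $|c_P-c_Q|\leq8a\rho_P$, so $|H_P\cap H_Q|\geq c\rho_P^n$. If $\eps$ is small, Lemma \ref{round}(a) shows that $\Ow(P)$ meets $\Ow(Q)$. So one of the balls is an ancestor of the other, which contradicts \eqref{jump}.

Now fix $Q$. After a similarity of $\Hs$ we may assume $c_Q=0$ and $\rho_Q=1$. Write $W=W_Q$ and $m=\mu(W)/\theta_k$. Fix a smooth $\phi\geq0$ with integral $1$ and support in $B(0,a)$, and set
\[
\phi^\pm(x)=\phi(x-(1\pm2a)e_n).
\]
Then $\phi^-$ is supported in $H_Q$ and $\phi^+$ outside $H_Q$. Also $\phi^+-\phi^-=\partial_n\zeta$ for a function $\zeta\in C_0^\infty(W)$ that depends only on $n$.

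\textit{Step 1: $W$ is covered soon after time $k$.} By Lemma \ref{round}(a), $F(W)$ meets $Q$. So $F(W)\subset e^{C\beta}Q$ by Lemma \ref{osclemma}(a). From \eqref{parent} we get $t\Lambda P\subset4tP^+$ for every ball $P$ of the construction and every $t\geq1$. By induction $4(\Lambda/4)^jQ\subset G_{k+j+1}$. Since $\Lambda/4\geq e^{\beta h/2}$, we conclude that $F(W)\subset G_{k'}$ for some $k'\leq k+C_0/h$. For $l<k'$ we have $\theta_l\geq c\,\theta_k$. The definition of $\mu$ therefore gives
\begin{equation}\label{step1}
1=\int\phi^+\leq Cm+\sum_P\int_{\Gamma(P)}\phi^+,
\end{equation}
where $P$ runs over the round balls of generation less than $k'$. We divide these balls into three classes, using a large constant $L$.

\textit{Step 2: $Q$ and its descendants.} For these $\Gamma(P)\subset F^{-1}(\widehat Q)$. By Lemma \ref{round}(a) they contribute at most $C\eps$ to \eqref{step1} in total.

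\textit{Step 3: the other balls with $\rho_P\leq L$.} We claim that $\Gamma(P)\cap W=\emptyset$ if $\eps$ is small in terms of $n$ and $L$. Suppose not, and put $t=|c_P|$. By Lemma \ref{round}(b),
\begin{equation}\label{through}
\big|\rho_P-\sqrt{1+t^2}\big|\leq5a.
\end{equation}
In particular $\rho_P\geq\max(t,1)-1/4$. So $H_P\cap H_Q$ contains a half-ball of radius $1/4$ centered on the segment $[0,c_P]$. By Lemma \ref{round}(a), $\Ow(P)$ meets $\Ow(Q)$, and hence $P$ is an ancestor of $Q$. Then $\Ow(Q)\subset\Ow(P)$ and $|H_Q\setminus H_P|\leq C\eps L^n$. This forces $\rho_P\geq1+t-a$, since otherwise $H_Q\setminus H_P$ would contain a half-ball of radius $a/2$. Combining this with \eqref{through},
\[
\frac t{1+t}\leq1+t-\sqrt{1+t^2}\leq6a.
\]
Thus $t\leq12a$ and $\rho_P\leq1+17a$, which contradicts \eqref{jump}.

\textit{Step 4: the other balls with $\rho_P>L$.} Suppose that $\Gamma(P)$ meets $W$. By Lemma \ref{round}(b), the horizontal unit vector $e=-c_P/|c_P|$ satisfies
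\[
|\rho_P\nabla u_P-e|\leq C(\eps+1/L)\qquad\text{on }\Gamma(P)\cap W.
\]
Let $v$ be $\rho_P$ times the truncation of $u_P$ to the interval $J_P$. Then $\nabla v=\rho_P\nabla u_P\,\chi_{A(P)}$, and $|\nabla v|\leq w_P$ on $A(P)$. Integration by parts gives
\[
\int\big(\partial_n\zeta\,\partial_ev-\partial_e\zeta\,\partial_nv\big)\,dx=0.
\]
Splitting this integral between $\Gamma(P)$ and $A(P)\setminus\Gamma(P)$, we find
\[
\int_{\Gamma(P)}\phi^+\leq\int_{\Gamma(P)}\phi^-+C(\eps+1/L)\,|\Gamma(P)\cap W|+C\int_{W\cap A(P)\setminus\Gamma(P)}w_P.
\]
Sum over $P$. The last terms add up to at most $Cm$, and the middle terms to at most $C(\eps+1/L)$. The first owner of a point of $F(\Gamma(P))$ is $P^+$, and $Q$ is not an ancestor of $P$. Hence $F(\Gamma(P))$ does not meet $\Ow(Q)$. So the first terms add up to at most $C|H_Q\setminus F^{-1}(\Ow(Q))|\leq C\eps$.

Altogether \eqref{step1} becomes $1\leq Cm+C(\eps+1/L)$, with $C$ depending only on $n$. Choose first $L$ large and then $\eps$ small. Then $m\geq c$.
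\end{proof}

\begin{proof}[Proof of Proposition \ref{mainprop}]
Fix $\eps$ as in Lemma \ref{top}. We first show that
\begin{equation}\label{Ybound}
Y\leq C\mu(\Hs)+CM_*.
\end{equation}
The points with $\tau(z)>k_*-C_0/h$ contribute at most $CM_*$ to $Y$. The points that lie in none of the sets $F(\Gamma(P))$ contribute at most $\mu(\Hs)$, because $\tau(z)$ is not less than the time when $z$ is first covered. Any other point $z$ lies in $F(\Gamma(P))$ for some round $P$. Let $Q$ be the last round ball in the line $P,P^+,\dots$ before generation $\tau(z)$. Then $Q$ is terminal, $z\in\widehat Q$, and the generation $k$ of $Q$ satisfies $k<\tau(z)\leq k_*-C_0/h$. By Lemma \ref{top}, the points that lead to a given $Q$ contribute at most $\theta_k\nu(\widehat Q)\leq C\mu(W_Q)$. The balls $W_Q$ are disjoint, so \eqref{Ybound} follows.

Lemma \ref{repeat}, \eqref{Ybound}, \eqref{mubound} and \eqref{bal} now give
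\[
X\leq C\log(1/h)\,(m_0+\E+hX+M_*)\leq C\log(1/h)\,(M_*+hX).
\]
The sum $X$ is finite and $C$ depends only on $n$. Choose $K_0(n)$ so large that $Ch\log(1/h)\leq1/2$ and the earlier conditions on $h$ hold. Then $hX\leq M_*$, and \eqref{bal} yields $m_0\leq CM_*$.
\end{proof}

To return to the ball we must send a boundary point to infinity while keeping $M$ bounded. In the rest of the paper constants may depend on both $n$ and $K$.

\begin{lemma}\label{pole}
There is $\delta=\delta(n,K)>0$ with the following property. If $f:\B\to\Omega$ is $K$-quasiconformal, $a_f(0)\geq1/2$ and $y_0\in\partial\Omega$, then for some $\omega\in\Sn$
\[
\int_{f^{-1}(B(y_0,2\delta))}|x-\omega|^{-2n}\,dx\leq C.
\]
\end{lemma}
\begin{proof}
Let $\delta<1/8$, and let $v$ be the truncation of $\log(4|f-y_0|)/\log(8\delta)$ to $[0,1]$. Then $v=1$ on $f^{-1}(B(y_0,2\delta))$, and $v=0$ on a ball $B(0,c)$ by Lemma \ref{osclemma}(a). By \eqref{energy},
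\[
\int_\B|\nabla v|^n\leq\eta:=C\big(\log(1/(8\delta))\big)^{1-n}.
\]
By Vitali's covering lemma there is $\omega\in\Sn$ such that the sets $D_j=\B\cap B(\omega,2^{1-j})$ satisfy
\[
\int_{D_j}|\nabla v|^n\leq C\eta\,2^{-j(n-1)}\qquad\text{for all }j\geq0.
\]
The Poincar\'e inequality shows that the mean of $v$ over $D_0=\B$ is at most $C\eta^{1/n}$, and that the means over $D_j$ and $D_{j+1}$ differ by at most $C(\eta2^{-j(n-1)})^{1/n}$. So all these means are at most $1/2$ if $\delta$ is small. The Sobolev-Poincar\'e inequality with exponent $4n$ then gives
\[
|\{v=1\}\cap D_j|\leq C2^{-jn}\,2^{-4j(n-1)}.
\]
Multiply by $2^{2jn}$ and sum over $j$. The series converges because $4(n-1)>n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
We may assume $0\in\partial\Omega$, $|f(0)|=a_f(0)=1$ and $t<\delta/4$. Consider first the set $E$ where $a_f<t$ and $|f|\leq1$. For $x\in E$ let $y_x\in\partial\Omega$ be a point nearest to $f(x)$, and put $Q^x=B(y_x,2|f(x)-y_x|)$. Then $|y_x|<2$, $r(Q^x)<\delta$ and $f(x)\in Q^x$. By Lemma \ref{osclemma}(a), $f^{-1}(Q^x)$ contains $B(x,c(1-|x|))$. Hence
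\[
|f^{-1}(Q^x)|\geq c\,t^{-n}r(Q^x)^n.
\]

Cover $\partial\Omega\cap B(0,2)$ by at most $C$ balls $B(y_0,\delta)$ with $y_0\in\partial\Omega$. For each $y_0$ take $\omega$ from Lemma \ref{pole}, and a sense-preserving M\"obius map $\Phi:\B\to\Hs$ with $|D\Phi(x)|=2|x-\omega|^{-2}\geq1/2$. The mapping $F=f\circ\Phi^{-1}$ has $M\leq C$, and preimages under $F$ have at least $2^{-n}$ times the measure of the preimages under $f$. Apply Proposition \ref{mainprop} with $\lambda=ct^{-n}$ to finite unions of those balls $Q^x$ that are centered in $B(y_0,\delta)$. Exhausting their full union and summing over $y_0$, we obtain $|E|\leq Ct^{n/(\beta-1)}$.

Of the normalization, this argument used only $a_f(0)\geq1/2$. Let $\tilde f$ be $f/|f|^2$ followed by a reflection in a hyperplane through $0$. The ball $B(f(0),1)\subset\Omega$ is inverted to a half-space, which shows that $a_{\tilde f}(0)\geq1/2$. If $a_f(x)<t$ and $|f(x)|>1$, then $|y_x|>1/2$, and so $a_{\tilde f}(x)<2t$ and $|\tilde f(x)|<1$. Applying the argument to $\tilde f$ and $2t$ completes the estimate. Its sharpness is shown in Section 6.
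\end{proof}

\section{$f\in H^p_I$ when $p<(n-1)/\beta$}
In this section $K\geq1$ is arbitrary. The growth exponent $\beta$ in the next lemma is known \cite{AK2}. The new point is that it can be lowered when $\beta<2$, that is, when $K<2^{n-2}$.

\begin{lemma}\label{growth}
There is $\gamma=\gamma(n,K)\in[1,\beta]$, with $\gamma<\beta$ if $K<2^{n-2}$, such that every $K$-quasiconformal $f:\B\to\R^n\setminus\{0\}$ satisfies
\[
|f(x)|\leq C|f(0)|(1-|x|)^{-\gamma}.
\]
\end{lemma}
\begin{proof}
Let $\alpha(T)$ be the supremum of $u(e^Te_n)-u(e_n)$, where $u=\beta^{-1}\log|F|$ and $F:\Hs\to\R^n\setminus\{0\}$ is $K$-quasiconformal. Then $\alpha$ is positive and subadditive. By M\"obius invariance, $|f(x)|\leq|f(0)|e^{\beta\alpha(T)}$ with $e^T=(1+|x|)/(1-|x|)$. It therefore suffices to prove that $\alpha(T)\leq T+C$, and that $\alpha(T)<T$ for some $T$ if $\beta<2$.

Suppose $u(e_n)=0$ and $u(e^Te_n)=\ell>0$. Put $dm=|x|^{-n}dx$ and
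\[
\xi=x\cdot\nabla u,\qquad j=\frac{K|x|^nJ_F}{\beta^n|F|^n},\qquad\Psi=j-n\xi+n-1.
\]
Then
\begin{equation}\label{chain}
|\xi|\leq|x||\nabla u|\leq\frac{|x||DF|}{\beta|F|}\leq j^{1/n}.
\end{equation}
So $\Psi=(j-|\xi|^n)+\psi(|\xi|)+n(|\xi|-\xi)$ is a sum of three nonnegative terms. Let $A_T=\{x\in\Hs:1<|x|<e^T\}$ and $E=A_T\cap\{0<u<\ell\}$. A change of variables gives $\int_Ej\,dm\leq\kappa\ell$. Applying Lemma \ref{osclemma}(a) along a chain of balls, we get $|u(r\omega)-u(re_n)|\leq C\log(2/\omega_n)$ for $\omega\in\Sn\cap\Hs$, and this bound is integrable in $\omega$. Integrating the truncation of $u$ to $[0,\ell]$ along rays therefore gives $\int_E\xi\,dm\geq\kappa\ell-C$. Since $m(A_T)=\kappa T$,
\begin{equation}\label{calib}
\int_E\Psi\,dm+(n-1)\,m(A_T\setminus E)\leq(n-1)\kappa(T-\ell)+C.
\end{equation}
In particular $\alpha(T)\leq T+C$.

Now assume that $\alpha(T)\geq T$ for all $T$. For $T=i^2$ choose $F$ with $\ell>T-1$. Divide $A_T$ into $i$ half-annuli of logarithmic width $i$. One of them contributes at most $C/i$ to the left side of \eqref{calib}. Let $r_i$ be the geometric mean of its radii, and put $F_i(x)=F(r_ix)/|F(r_ie_n)|$. The functions $\xi$ and $j$ of $F_i$ tend to $1$ in measure on compact subsets of $\Hs$. By Lemma \ref{osclemma}(a), $\log|F_i|$ is locally uniformly bounded. The compactness facts of Section 2 provide a limit $F$ with $|F(e_n)|=1$ and $\xi=j=1$ almost everywhere. It is not constant, and so it is $K$-quasiconformal.

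For this limit equality holds throughout \eqref{chain}. Hence $\nabla u=x/|x|^2$, $|F(x)|=|x|^\beta$ and $|DF(x)|=\beta|x|^{\beta-1}$. It follows that $F$ maps the hemisphere of radius $r$ into a cap of angular radius $\beta\pi/2$ on the sphere of radius $r^\beta$. On the other hand $j=1$ gives
\[
m(F(A_1))=\kappa\beta^n/K=2\kappa\beta=m(\{1<|z|<e^\beta\}).
\]
So the caps have full measure, and $\beta\geq2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hardythm}]
Assume $0\in\partial\Omega$ and $|f(0)|=a_f(0)=1$. Let $\gamma$ be as in Lemma \ref{growth} and $p_0=(n-1)/\gamma<n$. We prove the weak-type estimate with exponent $p_0$. This gives all the assertions except the example, which is in Section 6.

By Lemma \ref{koebe}, the connected set $f(\frac12\B)$ has bounded diameter and its distance to $\partial\Omega$ is bounded below. Hence $|f|_I\leq C$ and $|f|\leq2^{j_0}$ on $\frac12\B$, for some $j_0=j_0(n,K)$. Let $E_{j_0}=\{|f|\leq2^{j_0+1}\}$ and $E_j=\{2^j<|f|\leq2^{j+1}\}$ for $j>j_0$, and put
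\[
L_j(\omega)=\int_{1/2}^1\big(|Df|\chi_{E_j}\big)(r\omega)\,dr.
\]
By Lemma \ref{growth}, $1-|x|\leq C2^{-j/\gamma}$ on $E_j$. Also $\int_{E_j}|Df|^n\leq C2^{jn}$. So H\"older's inequality gives
\[
\int_{\Sn}L_j^n\,d\sigma\leq C2^{j(n-p_0)}.
\]
Since $p_0<n$, the sum $S_j=L_{j_0}+\dots+L_j$ obeys the same bound. Thus $\sigma(\{S_j\geq2^j\})\leq C2^{-jp_0}$. For almost every $\omega$ with $S_j(\omega)<2^j$, the image of the radius does not cross the annulus $2^j<|z|\leq2^{j+1}$. Then $\sup_r|f(r\omega)|_I\leq C+S_j(\omega)\leq C2^j$, and the estimate follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
Normalize $f$ as above, and cover $\B$ by Whitney balls with bounded overlap. By Lemma \ref{koebe},
\begin{equation}\label{change}
\int_\Omega a_g^p\approx\int_\B a_f^{n-p}.
\end{equation}
If $0\leq p-n<n/(\beta-1)$, this is finite by Theorem \ref{mainthm}. Suppose that $0<s=n-p<n/(\beta+1)$. Lemma \ref{koebe} gives $\int_{E_j}a_f^n\leq C2^{jn}$. Lemma \ref{growth} and Theorem \ref{hardythm} give $|E_j|\leq C2^{-j/\beta}2^{-j(n-1)/\beta}$. By H\"older's inequality
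\[
\int_\B a_f^s\leq C\sum_j2^{js}\,2^{-j(n-s)/\beta}<\infty.
\]
This proves \eqref{range}. If $p<q(n,K)$, apply the definition of $q(n,K)$ to the rescaled restriction of $f$ to $2B_x$. With Lemma \ref{koebe} this gives $\int_{f(B_x)}|Dg|^p\leq C\int_{f(B_x)}a_g^p$, and we sum over the covering. The last assertion is proved in the next section.
\end{proof}

\section{Extremal example for $K\geq2^{n-2}$}
We may assume that $K_0(n)\geq2^{n-2}$. Let $K\geq2^{n-2}$, so that $\beta\geq2$. The example is a radial stretch composed with one of the foldings used by Gehring and V\"ais\"al\"a \cite{GV}. Write the points of $\Hs$ as $x=(x',r\cos\varphi,r\sin\varphi)$ with $x'\in\R^{n-2}$ and $0<\varphi<\pi$, and put
\[
F(x)=|x|^{\beta-1}(x',r\cos2\varphi,r\sin2\varphi).
\]
This is a diffeomorphism of $\Hs$ onto the complement of a closed half-hyperplane. The singular values of $DF(x)$ are $|x|^{\beta-1}$ times $\beta,2,1,\dots,1$. Since $\beta\geq2$,
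\[
\frac{|DF|^n}{J_F}=\frac{\beta^n}{2\beta}=K.
\]

Let $\Phi:\B\to\Hs$ be a sense-preserving M\"obius map with $|\Phi(x)|=|x+e_n|/|x-e_n|$, and set $f=F\circ\Phi$. For $n=2$ and $K=1$ this is the Koebe function, up to normalization. By Lemma \ref{koebe},
\[
|f(x)|=\frac{|x+e_n|^\beta}{|x-e_n|^\beta},\qquad a_f(x)\approx\frac1{|Dg(f(x))|}\approx\frac{|x+e_n|^{\beta-1}}{|x-e_n|^{\beta+1}}.
\]
The first formula shows that $f\notin H^{(n-1)/\beta}$, which completes Theorem \ref{hardythm}. The second gives $|\{a_f<t\}|\approx t^{n/(\beta-1)}$ for small $t$, so Theorem \ref{mainthm} is sharp. It also shows that $\int_\B a_f^{n-p}$ diverges at $-e_n$ when $p\geq n\beta/(\beta-1)$, and at $e_n$ when $p\leq n\beta/(\beta+1)$. By \eqref{change} this completes Corollary \ref{maincor}.

For $n\geq3$ the inner dilatation of $f$ is $2\beta$, which is at most $K$ as soon as $\beta^{n-2}\geq4$. So for large $K$ all the exponents above remain sharp if $K$-quasiconformality is defined by the maximal dilatation, as in \cite{Va}.

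\begin{thebibliography}{99}
\bibitem{SHI} A. Agazzi, K. Astala, R. Ba\~nuelos et al., \textit{Sharp higher integrability theory, Part I: The $L^p$-norm of the Beurling-Ahlfors transform}, arXiv:2609.28311.
\bibitem{AFP} L. Ambrosio, N. Fusco and D. Pallara, \textit{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.
\bibitem{As} K. Astala, \textit{Area distortion of quasiconformal mappings}, Acta Math. 173 (1994), 37--60.
\bibitem{AG} K. Astala and F. W. Gehring, \textit{Quasiconformal analogues of theorems of Koebe and Hardy-Littlewood}, Michigan Math. J. 32 (1985), 99--107.
\bibitem{AK1} K. Astala and P. Koskela, \textit{Quasiconformal mappings and global integrability of the derivative}, J. Anal. Math. 57 (1991), 203--220.
\bibitem{AK2} K. Astala and P. Koskela, \textit{$H^p$-theory for quasiconformal mappings}, Pure Appl. Math. Q. 7 (2011), 19--50.
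\bibitem{BIPS} I. Binder, O. Ivrii, I. Prause and S. Smirnov, \textit{Brennan's conjecture and the universal integral means spectrum}, arXiv:2610.23853.
\bibitem{Br} J. E. Brennan, \textit{The integrability of the derivative in conformal mapping}, J. London Math. Soc. (2) 18 (1978), 261--272.
\bibitem{CM} L. Carleson and N. G. Makarov, \textit{Some results connected with Brennan's conjecture}, Ark. Mat. 32 (1994), 33--62.
\bibitem{FJ} N. Fusco and V. Julin, \textit{A strong form of the quantitative isoperimetric inequality}, Calc. Var. Partial Differential Equations 50 (2014), 925--937; arXiv:1111.4866.
\bibitem{Ge} F. W. Gehring, \textit{The $L^p$-integrability of the partial derivatives of a quasiconformal mapping}, Acta Math. 130 (1973), 265--277.
\bibitem{GV} F. W. Gehring and J. V\"ais\"al\"a, \textit{The coefficients of quasiconformality of domains in space}, Acta Math. 114 (1965), 1--70.
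\bibitem{JW} D. Jerison and A. Weitsman, \textit{On the means of quasiregular and quasiconformal mappings}, Proc. Amer. Math. Soc. 83 (1981), 304--306.
\bibitem{Je} R. L. Jerrard, \textit{Lower bounds for generalized Ginzburg-Landau functionals}, SIAM J. Math. Anal. 30 (1999), 721--746.
\bibitem{KB} P. Koskela and S. Benedict, \textit{Intrinsic Hardy-Orlicz spaces of conformal mappings}, arXiv preprint, 2014.
\bibitem{No} C. A. Nolder, \textit{The $H^p$-norm of a quasiconformal mapping}, J. Math. Anal. Appl. 275 (2002), 557--561.
\bibitem{OAI} OpenAI, \textit{Brennan's conjecture and sharp inverse-square integral means}, preprint, 2026, github.com/openai/math.
\bibitem{Re} Yu. G. Reshetnyak, \textit{Space mappings with bounded distortion}, Transl. Math. Monogr. 73, Amer. Math. Soc., 1989.
\bibitem{Sa} E. Sandier, \textit{Lower bounds for the energy of unit vector fields and applications}, J. Funct. Anal. 152 (1998), 379--403.
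\bibitem{SHI2} \textit{Sharp higher integrability and extremal distributions for mappings of bounded distortion}, arXiv:2612.42134.
\bibitem{Va} J. V\"ais\"al\"a, \textit{Lectures on $n$-dimensional quasiconformal mappings}, Lecture Notes in Math. 229, Springer, 1971.
\end{thebibliography}
\end{document}
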